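# Strict composition in opetopic categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** An opetopic set has strict composition if its cells of each positive dimension form a polynomial monad, linked to the next one by a monad map out of its Baez–Dolan construction. The laws of associativity, units and interchange then hold as equations. We prove that every weak $n$-category in the sense of Baez and Dolan is equivalent to one with strict composition. We then show that opetopic $(\infty,n)$-categories with strict composition, and strict functors between them, have the homotopy theory of complete $n$-fold Segal spaces. In particular, opetopic groupoids with strict composition and weak division model all homotopy types. The statement of Kapranov and Voevodsky, which is false for globes, thus holds for opetopes.

## Introduction

Every bicategory is equivalent to a strict $2$-category, but the analogous statement fails in dimension $3$. Kapranov and Voevodsky [15] claimed that strict $\omega$-categories with weak inverses model all homotopy types, and Simpson [22] showed that they miss the $3$-type of $S^2$. It has since been a basic problem to decide how much of the structure of a higher category can be made strict.

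The usual approach is to give up one of the laws. Gordon, Power and Street [8] weaken interchange in dimension $3$. Simpson proposed to weaken the units instead, and Joyal and Kock [13] did this for simply connected $3$-types. Henry [10] modelled all homotopy types by groupoids with weak units and a strict composition of regular diagrams. Chanavat and Hadzihasanovic [4] proved a semi-strictification theorem for all $n$, which is the closest predecessor of the present work. Their composition of round diagrams is strictly associative, their units are weak, and their comparison is with a weak model built from the same shapes. Paoli [20] keeps strict composition but gives up having sets of cells.

Here we keep all the laws, and the sets of cells, and change the shapes. Baez and Dolan [1] defined a weak $n$-category as an opetopic set in which composites are witnessed by universal cells. Call it *strict* if one witness is chosen for each pasting diagram, in such a way that the chosen composite of chosen witnesses is again chosen. Cheng [5] considered choices of this kind in dimension $2$, where they give $2$-categories, and pointed out the difficulty of stating a coherence theorem in the opetopic setting. In the language of Kock, Joyal, Batanin and Mascari [16], the structure is a sequence of polynomial monads $X_1,X_2,\dots$ with monad maps
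$$X_k^+\longrightarrow X_{k+1}$$
out of their Baez–Dolan constructions. No coherence data are involved. What remains weak is division by a universal cell, which is only possible up to higher cells, as with the inverses of [15].

There are two main results, valid for every finite $n$. *Every opetopic $n$-category, and every opetopic $(\infty,n)$-category, is equivalent to a strict one* (Theorem 4.3). *The category of strict opetopic $(\infty,n)$-categories and strict functors, localised at the equivalences, is the standard $\infty$-category of $(\infty,n)$-categories* (Theorem 5.4). The same holds for $n$-categories (Corollary 5.5). These are equivalences of $\infty$-categories; we do not construct a Quillen model structure.

The reason is that trees decorated by a polynomial monad have no automorphisms, even in the presence of nullary operations. Freely adjoining cells to a strict opetopic structure therefore never involves a quotient by a symmetric group, and so loses no homotopical information. This is the tameness phenomenon of Batanin and Berger [3], and a similar consideration guides [10]. Our other tool is the monoidal envelope, used for strictification by Hermida [11]. Homotopy coherent envelopes appear in [18, §2.2.4] and, with enrichment, in [23]. We prove directly the form that we need.

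Section 1 contains the definitions, which are elementary. Section 2 treats one step of the Baez–Dolan construction homotopically, and Section 3 iterates it to attach an $(\infty,n)$-category to an opetopic one. Sections 4 and 5 prove the two main theorems. Section 6 specialises to groupoids and shows where the Eckmann–Hilton argument stops.

## 1 Opetopic categories, weak and strict

### Opetopic sets and strict composition

**1.1 Operads over a polynomial monad.** Polynomial monads are as in [16]; in particular each operation has finitely many inputs. The Baez–Dolan construction $Q^+$ has as types the operations of $Q$, and as operations the $Q$-trees. Its algebras are the polynomial monads over $Q$ with the same types as $Q$ [16, §3].

Let $O$ be a polynomial monad and $X$ a set over its set of types. An element of the free algebra $O(X)$ is written $D=\theta(x_e)$. Here $\theta$ is an operation, and each input $e$ of $\theta$ carries a label $x_e\in X$ of the right type. We regard $X$ as a subset of $O(X)$.

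Let $O_X$ be the polynomial monad with set of types $X$ whose operations are the pairs $(D,y)\in O(X)\times X$ with $D$ and $y$ of equal type. Composition is substitution. Put
$$O\langle X\rangle=(O_X)^+ .$$
We call an $O\langle X\rangle$-algebra an *operad on $(O,X)$*. It is a family $M(D,y)$ with units in $M(x,x)$ and associative, unital compositions
$$M(\theta(x_e),y)\times\prod_e M(D_e,x_e)\longrightarrow M(\theta(D_e),y).$$

An $O$-algebra $A$, with structure map $\mathrm{ev}$, gives an operad $\int A$ on $(O,A)$. The set $\int A(D,y)$ is a singleton if $\mathrm{ev}\,D=y$, and is empty otherwise.

**1.2 Opetopic sets.** Fix a polynomial monad $P$. Following [1], an *opetopic set* $X$ over $P$ is a sequence of sets $X_k$, each lying over the set of types of a polynomial monad $O_k$, where
$$O_0=P,\qquad O_{k+1}=O_k\langle X_k\rangle .$$
The elements of $X_k$ are the *$k$-cells*, the types of $O_k$ are the *$k$-frames*, and the elements of $O_k(X_k)$ are the *pasting diagrams* of $k$-cells. We write $X_k(\varphi)$ for the set of cells of frame $\varphi$, and call such cells *parallel*. A cell of frame $(D,y)$ is written $u:D\to y$.

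The main case is the identity monad $P=\mathrm{Id}$. If moreover each frame contains exactly one cell, then the $O_k$ are the monads of opetopes of [16]. We allow other $P$ so that the tail $X_{\ge k}=(X_k,X_{k+1},\dots)$ is again an opetopic set, over $O_k$.

A map $f:X\to C$ is a sequence of functions $X_k\to C_k$ respecting frames. It induces cartesian monad maps $O_k(X)\to O_k(C)$, and we denote restriction of algebras by $f^*$.

**1.3 Strict composition.** A *strict composition* on $X$ is a set of cells of positive dimension, called *thin*, such that:

- (S1) each pasting diagram $D$ is the source of exactly one thin cell $\kappa_D$;
- (S2) if $D$ is a pasting diagram of thin cells, then the target of $\kappa_D$ is thin.

Here, and in (U2) below, the diagram has positive dimension and may contain no cells. The word "thin" is borrowed from Dakin's $T$-complexes [6], in which all horns have unique thin fillers. A map is *strict* if it preserves thin cells.

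**1.4 Lemma.** *A strict composition is the same as an $O_k$-algebra structure on each $X_k$, together with maps of operads $\kappa:\int X_k\to X_{k+1}$.*

*Proof.* Given the thin cells, let $\mathrm{ev}\,D$ be the target of $\kappa_D$. The empty diagram of frame $(x,x)$ has a thin value by (S2), so $\mathrm{ev}\,x=x$.

Let $x_e=\mathrm{ev}\,D_e$, and graft the cells $\kappa_{D_e}$ onto $\kappa_{\theta(x_e)}$. The value of this diagram is a thin cell $\theta(D_e)\to\mathrm{ev}\,\theta(x_e)$. By (S1), $\mathrm{ev}\,\theta(D_e)=\mathrm{ev}\,\theta(x_e)$. Hence $X_k$ is an algebra, and (S2) says that $\kappa$ is a map of operads. Conversely, declare the images of the maps $\kappa$ to be thin. ∎

For $k\ge1$ the algebra $X_k$ is a polynomial monad with types $X_{k-1}$, and $\int X_k=X_k^+$. This is the description given in the introduction.

### Universal cells

**1.5 Contexts.** A *marking* of $X$ is a set of cells of positive dimension, called *universal*. If there is a universal cell $D\to y$, we say that $y$ is a *composite* of $D$.

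A *$k$-context* $c:\varphi\to\psi$ is a pasting diagram of $k$-cells, of frame $\psi$, with one vacant position of frame $\varphi$. Filling it with a cell $a$ gives a diagram $c[a]$. The context is *solvable* if every cell of frame $\psi$ is a composite of some $c[a]$. Two kinds of context, both trees with two dots, will be needed.

(i) A cell $u:D\to y$ and a cell $z$ parallel to $y$ give the context
$$-\circ u:(y,z)\longrightarrow(D,z).$$

(ii) A context $c$, a universal cell $w:c[a]\to b$, and a cell $a'$ parallel to $a$ give the context
$$w\circ-:(a',a)\longrightarrow(c[a'],b).$$
Its vacant dot is grafted onto the input of $w$ that was vacant in $c$. We say that it is *derived* from $c$.

A context is *balanced* if it is solvable and so are all the contexts obtained from it by repeated derivation.

**1.6 Opetopic categories.** An *opetopic $(\infty,n)$-category* is a marked opetopic set such that:

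- (U1) every pasting diagram has a composite;
- (U2) every composite of a diagram of universal cells is universal;
- (U3) a cell $u$ is universal if and only if all the contexts $-\circ u$ are balanced;
- (U4) every cell of dimension $>n$ is universal.

The last two conditions determine the marking, by descending induction. We have an *opetopic $n$-category* if, in addition, every pasting diagram of $k$-cells with $k\ge n$ is the source of only one cell.

A *strict* opetopic $(\infty,n)$-category or $n$-category is one equipped with a strict composition whose thin cells are universal.

**1.7 Remark.** These $n$-categories are those of Baez and Dolan, in the form with unordered faces given by Cheng [5, §1]. There, solvability is only demanded of $k$-contexts with $k\le n+1$, and (U3) only of cells of dimension $\le n$. The remaining cases are automatic. Indeed, cells of dimension $>n$ with the same source are equal. So in each remaining case of (i) or (ii), the only cell to be reached is $u$ or $w$ itself, and an identity cell solves the problem.

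**1.8 Equivalences.** A *functor* $f:X\to C$ is a map preserving universal cells. It is an *equivalence* if it reflects universal cells and if, for each frame $\varphi$ of $X$ and each cell $y$ of frame $f\varphi$, there are a cell $x$ of frame $\varphi$ and a universal cell $fx\to y$.

A *trivial fibration* is a map that preserves and reflects universal cells and for which every $X_k(\varphi)\to C_k(f\varphi)$ is surjective. Between opetopic $(\infty,n)$-categories, such a map is an equivalence.

**1.9 Lemma.** *If $f:X\to C$ is a trivial fibration of marked opetopic sets, then $X$ satisfies* (U1)–(U4) *if and only if $C$ does.*

*Proof.* By induction on dimension $f$ has a section, so every diagram of $C$ lifts to $X$. A cell $y$ of $X$ is a composite of a diagram $D$ of the same frame if and only if $fy$ is a composite of $fD$. Hence a context $c$ is solvable if and only if $fc$ is. The contexts derived from $fc$ are the images of those derived from $c$, and the contexts $-\circ fu$ are the images of the contexts $-\circ u$. So each axiom transfers in both directions. ∎

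## 2 Envelopes

**2.1 Conventions.** Let $\mathcal S$ be the $\infty$-category of spaces. Let
$$\mathrm{Cat}_d\subset\mathrm{Seg}_d\subset\mathrm{Fun}((\Delta^{op})^d,\mathcal S)$$
consist of the complete $d$-fold Segal spaces and of all $d$-fold Segal spaces. Thus $\mathrm{Cat}_d$ is the $\infty$-category of $(\infty,d)$-categories, and $\mathrm{Cat}_0=\mathcal S$. We use the following standard facts.

(a) $\mathrm{Cat}_d$ is cartesian closed, and is presented by a left Bousfield localisation of the injective model structure on $d$-fold simplicial spaces [2]. The objects of $\mathrm{Cat}_{d+1}$ are the $\infty$-categories enriched in $\mathrm{Cat}_d$ [9], and they satisfy the enriched Yoneda lemma [12]. A map between them is an equivalence if and only if it is fully faithful and essentially surjective. A Segal object with complete homs has a fully faithful, essentially surjective completion.

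(b) The reflection $\mathrm{Fun}(\Delta^{op},\mathcal S)\to\mathrm{Seg}_1$ preserves finite products [21, Theorem 7.1]. It inverts the inner anodyne maps of simplicial sets, regarded as degreewise discrete simplicial spaces [14, §3].

(c) An $O$-algebra in an $\infty$-category with finite products is a product-preserving functor from the algebraic theory of $O$. A reflection that preserves finite products lifts to algebras. Algebras in $\mathcal S$ are presented by simplicial $O$-algebras, and are freely generated under sifted colimits by the finitely generated free algebras [17, §§5.5.8–5.5.9].

(d) Call a map of spaces *$r$-connected* if it is bijective on $\pi_i$ for $i<r$ and surjective on $\pi_r$. A map of simplicial spaces which is $(r-p)$-connected in each degree $p$ has an $r$-connected realisation [7, §2].

**2.2 The envelope.** Let $M$ be an operad on $(O,X)$. Its *envelope* is the category with set of objects $O(X)$ in which an arrow $D\to\theta(x_e)$ consists of a decomposition $D=\theta(D_e)$ and an element of $\prod_eM(D_e,x_e)$. There is one such category for each type of $O$, and together they form an $O$-algebra in categories. The arrows from $D$ to $y\in X$ are the elements of $M(D,y)$.

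Let $NM$ be the nerve of the envelope. We have $N_0M=O(X)$, and each $N_pM$ is a sum of finite products of values of $M$. Applied to simplicial operads, $N$ therefore preserves weak equivalences. It induces a functor from operads in $\mathcal S$ to $O$-algebras in $\mathrm{Seg}_1$ under $O(X)$, and this functor preserves sifted colimits degreewise. Applied objectwise, it takes operads in $\mathrm{Seg}_d$ to algebras in $\mathrm{Seg}_{d+1}$.

For an operad $M$ in spaces, let $|NM|$ be the realisation of $NM$. For simplicial operads we take this to be the diagonal. By 2.1(d), for $r\ge0$,
$$M\to M'\ \text{ is $r$-connected}\quad\Longrightarrow\quad |NM|\to|NM'|\ \text{ is $(r+1)$-connected}.\tag{1}$$

Let $F(K)$ be the free operad on a family of sets $K(D,y)$. Its operations are trees with dots labelled in $K$, so the arrows of its envelope are forests of such trees. Let $N'\subset NF(K)$ consist of the simplices whose composite arrow is a forest without inner edges.

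**2.3 Lemma.** *The inclusion $N'\subset NF(K)$ is inner anodyne.*

*Proof.* For an inclusion $A\subset A'$ of simplicial sets, consider
$$(\Delta^0\star A\star\Delta^0)\cup(\Delta^0\star A')\cup(A'\star\Delta^0)\ \subset\ \Delta^0\star A'\star\Delta^0.\tag{2}$$
The inclusions for which (2) is inner anodyne are closed under pushouts, transfinite composites and retracts. For $\Lambda^m_i\subset\Delta^m$, (2) is the inner horn $\Lambda^{m+2}_{i+1}$, and for $\emptyset\subset\Delta^0$ it is $\Lambda^2_1$. Hence (2) is inner anodyne when $A$ is empty and $A'$ is weakly contractible.

For a forest $T$, let $L(T)$ be the poset of sets of dots that are closed in the direction of the leaves. The $p$-simplices of $NF(K)$ with composite $T$ correspond to the chains $S_0\subset\dots\subset S_p$ in $L(T)$ that run from the least element to the greatest. Any other chain gives a simplex whose composite has fewer dots.

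Adjoin the forests with inner edges to $N'$ in order of their number of dots. Each step is a pushout of (2), where $A$ is empty and $A'$ is the nerve of $L(T)$ with its two ends removed.

Let $S_{\rm top}$ be the set of dots with no dot above them. It is a nonempty proper subset, because $T$ has an inner edge. It meets every nonempty $S\in L(T)$. So the inclusions $S\supset S\cap S_{\rm top}\subset S_{\rm top}$ contract $A'$. ∎

**2.4 Proposition.** *The functor $N$, from operads on $(O,X)$ in $\mathrm{Seg}_d$ to $O$-algebras in $\mathrm{Seg}_{d+1}$ under $O(X)$, has a right adjoint $\Pi$. The value $\Pi Y(D,y)$ is the hom-object $Y(D,y)$, and the transpose of a map $NM\to Y$ is its effect on these hom-objects.*

*Proof.* First let $d=0$. The functor $\Phi(M)=\mathrm{Map}_{O(X)/}(NM,Y)$ takes sifted colimits to limits. We compute it on $F(K)$.

A $p$-simplex of $N'$ is an operation of $O$ each of whose inputs carries either an element of $X$, or an element of $K$ together with a surjection $[p]\to[1]$. So $N'_p$ is the free algebra on $X\sqcup(K\times\mathrm{Surj}([p],[1]))$. Checking degreewise, we see that $N'$ is the pushout of
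$$O(X)\longleftarrow O(K\times\partial\Delta^1)\longrightarrow O(K\times\Delta^1)$$
among $O$-algebras in simplicial spaces. By Lemma 2.3 and 2.1(b),(c), the algebras $N'$ and $NF(K)$ have the same maps into $Y$. Therefore
$$\Phi(F(K))\simeq\prod_{(D,y)}\ \prod_{K(D,y)}Y(D,y).$$

Thus $\Phi$ takes finite sums of free operads to products. By 2.1(c) it is represented by an operad $\Pi Y$ with the stated values. The description of the transpose holds for the generator of a free operad on one operation, hence in general by the Yoneda lemma.

For general $d$, apply this adjunction objectwise over $(\Delta^{op})^d$. ∎

**2.5 The operations of $\Pi Y$.** The counit $N\Pi Y\to Y$ preserves composition and the action of $O$. So the composite in $\Pi Y$ of $u:\theta(x_e)\to y$ with operations $u_e:D_e\to x_e$ is the arrow $u\circ\theta(u_e)$ of $Y$. In particular, $-\circ u$ acts on $\Pi Y$ by precomposition with $u$, and $w\circ-$ acts as the composite
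$$Y(a',a)\xrightarrow{\ c\ }Y(c[a'],c[a])\xrightarrow{\ w_*\ }Y(c[a'],b).\tag{3}$$

Let $M$ be any operad in $\mathrm{Cat}_d$. An *operation* is an object $u$ of some $M(D,y)$. It is *representing* if $-\circ u:M(y,z)\to M(D,z)$ is an equivalence for all $z$. Following [11], call $M$ *representable* if representing operations are closed under composition and each $D$ is the source of one.

**2.6 Proposition.** *An operad $M$ on $(O,X)$ in $\mathrm{Cat}_d$ is representable if and only if there is a map $NM\to Y$, to an $O$-algebra in $\mathrm{Cat}_{d+1}$, such that $X\to Y$ is essentially surjective and $M\to\Pi Y$ is an equivalence.*

*Any such map inverts exactly the representing operations, and is universal among maps to algebras in $\mathrm{Cat}_{d+1}$ which invert them. If $d=0$ and all operations are representing, then $Y\simeq|NM|$.*

*Proof.* Given such a map, the Yoneda lemma shows that the representing operations are those invertible in $Y$. They are closed under composition by 2.5, and there are enough of them by essential surjectivity.

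Conversely, let $M$ be representable. Let $W$ be the class of arrows of $NM$ all of whose components are representing. It contains the identities and is closed under the action of $O$. For $\alpha:D\to D'$ in $W$, choose a representing operation $u:D'\to y$. Then $u\alpha$ is representing too. Hence $\alpha^*:M(D',z)\to M(D,z)$ is an equivalence for all $z\in X$.

Let $\bar Y$ be the full subcategory of the completion of $NM$ spanned by $X$. By the enriched Yoneda lemma it is reflective, with representing operations as units. The units lie in $W$, and we have just shown that the reflection inverts $W$. So the reflection is the localisation at $W$.

Localisation at classes containing the identities commutes with finite products, since $\mathrm{Cat}_{d+1}$ is cartesian closed. Hence $\bar Y$ is an $O$-algebra, and $NM\to\bar Y$ is the universal algebra map inverting $W$. An algebra map inverts $W$ as soon as it inverts the representing operations. By construction $X\to\bar Y$ is essentially surjective and $\bar Y(D,y)\simeq M(D,y)$.

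For any other $Y$ as in the statement, the induced map $\bar Y\to Y$ is fully faithful and essentially surjective, hence an equivalence. In the last assertion, $W$ consists of all arrows. ∎

## 3 Realisation of opetopic categories

Fix $n\ge0$.

### Presentations

**3.1 Iterated envelopes.** To an opetopic set $X$ we attach $O_k$-algebras $Z_k=Z_k(X)$ satisfying
$$Z_k=|NZ_{k+1}|\quad(k\ge n),\qquad Z_k=NZ_{k+1}\quad(k<n).$$
For $k\ge n$, start with the discrete simplicial algebras $Z_k^0=O_k(X_k)$, and put $Z_k^{j+1}=|NZ_{k+1}^j|$. The inclusions of objects $Z_k^0\subset Z_k^1$ induce inclusions $Z^j_k\subset Z_k^{j+1}$. We let $Z_k$ be the union. For $k<n$, the second formula then defines an algebra in $(n-k)$-fold Segal spaces.

In every case the objects, or vertices, of $Z_k$ are the pasting diagrams of $k$-cells. The construction is strictly functorial in $X$, and preserves inclusions and directed unions.

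**3.2 Presentations.** Let $Y$ be a $P$-algebra in $\mathrm{Cat}_n$ and $h:Z_0\to Y$ a map of algebras. Put $Y_0=Y$ and $h_0=h$. Given $h_k:Z_k\to Y_k$, the algebra $Y_k$ lies under $O_k(X_k)$. We let $Y_{k+1}=\Pi Y_k$, and let $h_{k+1}$ be the transpose of $h_k$. For $k\geq n$ we regard the space $Y_k$ here as a constant Segal space.

Each $Y_k(\varphi)$ is an iterated hom-object of $Y$. A $k$-cell $x$ gives an object $h(x)$ of $Y_k$. A $(k+1)$-cell $u:D\to y$ thus gives an arrow $h(D)\to h(y)$ of $Y_k$, and we say that $h$ *inverts* $u$ if this arrow is invertible.

If $X$ is marked, we call $h$ a *presentation* when

- every map $X_k(\varphi)\to Y_k(\varphi)$ is essentially surjective, and
- the universal cells are exactly the cells inverted by $h$.

In that case $h_k$ is a presentation for $X_{\ge k}$, with $n$ replaced by $\max(n-k,0)$.

**3.3 Example.** Let $A$ be a $P$-algebra in sets. Put $X_0=A$ and $X_{k+1}=\int X_k$, and mark all cells of positive dimension. Then $Z_1(D,y)$ is empty unless $\mathrm{ev}\,D=y$, so evaluation defines a map $Z_0\to A$. It is a presentation, with $Y_k=X_k$.

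**3.4 Lemma.** *Let $h$ be a presentation. A cell $y$ is a composite of $D$ if and only if $h(D)\simeq h(y)$. A $k$-context $c:\varphi\to\psi$ is balanced if and only if it acts by an equivalence $Y_k(\varphi)\to Y_k(\psi)$.*

*Proof.* An invertible arrow $h(D)\to h(y)$ is equivalent to the image of a cell, and that cell is universal. This gives the first claim. It follows that $c$ is solvable if and only if its action is essentially surjective.

By (3), the contexts derived from $c$ act, up to equivalence, as the maps induced by $c$ on hom-objects. All these maps occur, since every object is equivalent to a cell. So $c$ is balanced if and only if its action is essentially surjective, and is so on all iterated hom-objects. This characterises the equivalences, by 2.1(a) and Whitehead's theorem. ∎

**3.5 Theorem.** *A marked opetopic set is an opetopic $(\infty,n)$-category if and only if it has a presentation. A presentation is universal among the maps from $Z_0$ to algebras in $\mathrm{Cat}_n$ which invert the universal cells.*

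*Proof.* *From a presentation to the axioms.* (U1) follows from Lemma 3.4 and essential surjectivity. (U2) holds because invertible operations of $\Pi Y_k$ are closed under composition. By Proposition 2.6, a cell is inverted if and only if it is representing; with Lemma 3.4 this gives (U3). Finally, (U4) holds because $Y_k$ consists of spaces for $k\ge n$.

*From the axioms to a presentation, in dimensions $\ge n$.* Let $\tau_r$ denote $r$-truncation. We prove by induction on $r\ge-1$:

$(*_r)$ for all $k\ge n$, every balanced $k$-context acts by an equivalence on $\tau_rZ_k$.

By (U1), each vertex of $Z_k$ is joined by an edge to a cell. So a solvable context acts surjectively on $\pi_0Z_k$. This gives $(*_{-1})$.

Assume $(*_r)$, and put $M=\tau_rZ_{k+1}$. Each operation of $M$ is equivalent to a cell $u$. The contexts $-\circ u$ are balanced by (U4) and (U3), so $u$ is representing. By Proposition 2.6, the spaces $M(D,y)$ are the path spaces of $|NM|$.

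Let $c$ be a balanced $k$-context. It acts surjectively on $\pi_0|NM|$. By (3), and by $(*_r)$ for its derived contexts, it acts by equivalences on path spaces. So it acts by an equivalence on $|NM|$. The map $Z_{k+1}\to M$ is $(r+1)$-connected, so $Z_k\to|NM|$ is $(r+2)$-connected by (1). This proves $(*_{r+1})$.

Hence balanced contexts act by equivalences on the $Z_k$ themselves. All operations of $Z_{k+1}$ are then representing, and Proposition 2.6 gives $Z_{k+1}\simeq\Pi Z_k$ for $k\ge n$. So the identity of $Z_n$ is a presentation for $X_{\ge n}$.

*Descending from $n$ to $0$.* Let $k<n$, and let $Z_{k+1}\to M$ be a presentation for $X_{\ge k+1}$. By Lemma 3.4 and (U3), a $(k+1)$-cell is universal if and only if it is representing in the operad $M$. Every operation is equivalent to a cell, and the value in $M$ of a pasting diagram is equivalent to any of its composites. So (U1) and (U2) show that $M$ is representable. Take $NM\to Y_k$ as in Proposition 2.6. Then
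$$Z_k=NZ_{k+1}\to NM\to Y_k$$
is a presentation for $X_{\ge k}$.

*The universal property.* Let $h$ be any presentation. For $k\ge n$, the map $h_k$ factors as $|NZ_{k+1}|\to|NY_{k+1}|\to Y_k$, and the second arrow is an equivalence by Proposition 2.6. All these $h_k$ are $0$-connected. By (1) they are therefore all $r$-connected for every $r$, hence equivalences.

Now let $k<n$, and assume the universal property of $h_{k+1}$. Let $Y'$ be an algebra in $\mathrm{Cat}_{n-k}$ under $O_k(X_k)$. By Proposition 2.4, the maps $Z_k\to Y'$ under $O_k(X_k)$ which invert the universal cells of dimension $>k+1$ correspond to maps $Y_{k+1}\to\Pi Y'$. These in turn correspond to maps $NY_{k+1}\to Y'$. By Proposition 2.6, those which also invert the universal $(k+1)$-cells correspond to maps $Y_k\to Y'$. Each correspondence is an equivalence of mapping spaces. ∎

### The realisation functor

**3.6 Discs.** Let $P=\mathrm{Id}$. Let $\mathcal M$ be the category of $n$-fold simplicial spaces, with the model structure presenting $\mathrm{Cat}_n$. Its cofibrations are the monomorphisms, and $Z_0(X)$ is an object of $\mathcal M$.

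Let $\Sigma K$ denote the nerve of the category with two objects and with $K$ as object of arrows from the first to the second. When passing from level $k+1$ to a level $k\ge n$, take the diagonal, as in 3.1. There are natural maps $\Sigma Z_{k+1}(D,y)\to Z_k$, and by iteration $\Sigma^kZ_k(\varphi)\to Z_0$. Put
$$\mathbb D^k=\Sigma^k(*),\qquad \partial\mathbb D^k=\Sigma^k(\emptyset).$$
Each $k$-frame $\varphi$ thus gives a map $\partial\varphi:\partial\mathbb D^k\to Z_0$. Each cell of frame $\varphi$ extends this map to $\mathbb D^k$.

Let $Y$ be fibrant and $h:Z_0\to Y$. A *filler* of $\varphi$ is an extension of $h\circ\partial\varphi$ to $\mathbb D^k$. Maps out of $\Sigma K$ with prescribed ends are maps from $K$ to a hom-object. Hence the space of fillers of $\varphi$ is the space of objects of $Y_k(\varphi)$, and the disc of a cell $x$ corresponds to $h(x)$.

For $k\ge1$, factor the projection $\mathbb D^k\to\mathbb D^{k-1}$ as a monomorphism $\mathbb D^k\to\mathbb J^k$ followed by a weak equivalence. By completeness, the space of extensions of a map $\mathbb D^k\to Y$ to $\mathbb J^k$ is contractible if that $k$-cell of $Y$ is invertible, and empty otherwise.

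The *realisation* $BX$ of a marked opetopic set is obtained from $Z_0(X)$ by attaching a copy of $\mathbb J^k$ along the disc of each universal $k$-cell. It is a functor of $X$. Theorem 3.5 says that a presentation $Z_0\to Y$ extends to a weak equivalence $BX\to Y$.

**3.7 Corollary.** *Let $f:X\to C$ be a functor of opetopic $(\infty,n)$-categories, and $h$ a presentation for $C$. The following are equivalent: $f$ is an equivalence; $h\circ Z_0(f)$ is a presentation; $Bf$ is a weak equivalence.*

*Proof.* A frame $\varphi$ and its image $f\varphi$ have the same fillers. So the first two conditions agree by Lemma 3.4. The third says that $h\circ Z_0(f)$ has the universal property of Theorem 3.5. Since $X$ has a presentation, this property characterises its presentations. ∎

## 4 The coherence theorem

**4.1 Adjoining operations.** Let $R$ be an operad on $(O,X)$ and $G(D,y)$ a family of sets. Write $R[G]$ for the coproduct of $R$ and $F(G)$.

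Its operations are the *alternating trees*. These are the $O_X$-trees with dots labelled in $R$ or in $G$, in which the labels alternate along inner edges, and in which the root edge and all the leaves are incident to $R$-dots. To compose such trees, graft them and contract the new inner edges by composing in $R$. An element of $R$ gives a one-dot tree, and an element of $G$ gives a dot surrounded by identities.

Every alternating tree is a composite of these, and evaluation of trees in any operad receiving $R$ and $G$ respects composition. So the alternating trees do form the coproduct. Compare [3].

**4.2 Lemma.** *For an operad $R$ in sets, $R[G]$ is also the coproduct of $R$ and $F(G)$ among operads in $\mathrm{Cat}_d$, for every $d\ge0$.*

*Proof.* Since $O_X$-trees have no automorphisms, each value of $R[G]$ is a sum of finite products of values of $R$ and $G$. The indexing set does not depend on $R$. Hence $R\mapsto R[G]$ preserves all weak equivalences of simplicial operads. Applying this to a cofibrant replacement of $R$ gives the case $d=0$.

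The inclusion $\mathcal S\subset\mathrm{Cat}_d$ preserves products and has a right adjoint. So the induced functor on operads preserves coproducts. ∎

The corresponding formula for commutative monoids involves symmetric powers, and the lemma is false for them. They are what one meets on adjoining cells to a globular strict $n$-category.

Given a strict composition, we write $R_k=\int X_{k-1}$ for $k\ge1$. We let $R_0$ be the initial $P$-algebra, so that $R_0[G]$ means the free algebra on $G$.

**4.3 Theorem.** *For every opetopic $(\infty,n)$-category $C$ there are a strict opetopic $(\infty,n)$-category $X$ and a trivial fibration $X\to C$. If $C$ is an opetopic $n$-category, then $X$ can be taken to be one too.*

*Proof.* Choose a presentation $h$ for $C$, with algebras $Y_k$ as in 3.2. We construct $X$ and $f:X\to C$ by induction on dimension.

Suppose they are given below dimension $k$, together with a map $R_k\to f^*Y_k$ of $O_k(X)$-algebras. For $k=0$ there is nothing to give. Put
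$$G_k(\varphi)=C_k(f\varphi),\qquad X_k=R_k[G_k].$$
By Lemma 4.2 the given map extends to an algebra map $g:X_k\to f^*Y_k$ agreeing with $h$ on $G_k$.

Let $f$ send each element of $G_k$ to the cell that it names. For any other $x\in X_k(\varphi)$, choose a cell $fx\in C_k(f\varphi)$ and an equivalence $g(x)\simeq h(fx)$. This is possible because $h$ is a presentation. These equivalences make $g$ a map under the free algebra $O_k(X_k)$.

To continue we need a map $R_{k+1}\to f^*Y_{k+1}$. Evaluation is a map $N(\int X_k)\to X_k$ sending all arrows to identities. Compose it with $g$ and transpose, to obtain
$$R_{k+1}\longrightarrow\Pi f^*Y_k .$$
Every operation is sent to an invertible arrow. On the other hand, the natural composite
$$Nf^*Y_{k+1}\to f^*NY_{k+1}\to f^*Y_k$$
transposes to a map $f^*Y_{k+1}\to\Pi f^*Y_k$. At $(D,y)$ this is the identity of $Y_k(fD,fy)$, so it is an equivalence. Composing with its inverse gives the required map.

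By Lemma 1.4, the inclusions $R_k\subset X_k$ define a strict composition on $X$. Mark a cell of $X$ when its image is universal. Then $f$ is a trivial fibration, by the choice of the $G_k$. So $X$ is an opetopic $(\infty,n)$-category by Lemma 1.9. If $x$ is thin, then $h(fx)\simeq g(x)$ is an invertible arrow, so $x$ is universal. Thus $X$ is strict.

Suppose $C$ is an $n$-category. Then $C_{\ge n}$ has a strict composition in which all cells of dimension $>n$ are thin. By Lemma 1.4 it is of the form of Example 3.3, so $Y_n\simeq C_n$ by Theorem 3.5. At stage $n$, take $X_n=f^*C_n$ instead, with $\kappa$ the given map $R_n\to f^*Y_n$. This is an ordinary homomorphism, since both algebras are discrete. For $k\ge n$ put $X_{k+1}=\int X_k=f^*C_{k+1}$. The preceding paragraph still applies, and $X$ is an $n$-category. ∎

The theorem holds over any polynomial monad $P$. When $P$ is the free-monoid monad, for instance, it strictifies monoidal $n$-categories.

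## 5 The homotopy theory of strict opetopic categories

From now on $P=\mathrm{Id}$. The construction of Theorem 4.3 involves choices. To compare strict functors with weak ones we need a functorial substitute.

### Cellular objects

**5.1 Generators.** An opetopic set $A$ with strict composition is *cellular* if it comes with sets of *generators* $G_k\subset A_k$ such that $A_k=R_k[G_k]$ for all $k$. A strict map out of $A$ is given by choosing, dimension by dimension, an image of the right frame for each generator.

One may add generators in any frames of $A$, keeping the old ones. By the description in 4.1, $A$ embeds in the result. The *skeleton* $A^{(k)}\subset A$ has the generators of dimension $\le k$, and $A^{(-1)}$ is empty. It agrees with $A$ up to dimension $k$, and its higher cells are all thin.

Write $B^tA$ for the realisation of $A$ with only the thin cells marked.

**5.2 Lemma.** *Let $A'$ be obtained from a cellular object $A$ by adding a set $G$ of generators of dimension $k$. Then*
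$$B^tA\ \cup_{G\times\partial\mathbb D^k}\ (G\times\mathbb D^k)\longrightarrow B^tA'$$
*is a trivial cofibration in $\mathcal M$.*

*Proof.* Abbreviate the source to $B^tA\cup G$. A simplex of $\mathbb D^k$ outside $\partial\mathbb D^k$ is a list of $k$ surjections onto $[1]$. Its image under the disc of $g\in G$ is a string of arrows of which exactly one lies outside $Z_1(A)$. That arrow is a string of the same kind, and so on down to $g$. So the list and $g$ can be read off the image, and the map is injective.

Consider first the case $A^{(k-1)}\subset A^{(k)}$. Let $Y$ be fibrant, and let $h:Z_0(A^{(k-1)})\to Y$ invert the thin cells. We compute the space $E$ of extensions of $h$ to $Z_0(A^{(k)})$ which invert the thin cells.

The two skeleta agree below dimension $k$, and have the same thin $k$-cells. Apply Proposition 2.4 $k$ times. Then $E$ becomes the space of extensions of $h_k:Z_k(A^{(k-1)})\to Y_k$ to $Z_k(A^{(k)})$ which invert all cells of dimension $>k$.

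From dimension $k$ on, the two skeleta are those of Example 3.3 for the algebras $R_k$ and $R_k[G_k]$. By Theorem 3.5, $E$ is the space of extensions of a map $R_k\to Y_k$ to $R_k[G_k]$. By Lemma 4.2 and 3.6, this is the product over the generators of the spaces of fillers of their frames. The equivalence is given by restriction to the discs. Since $Y$ and $h$ were arbitrary,
$$B^tA^{(k-1)}\cup G_k\longrightarrow B^tA^{(k)}\tag{4}$$
is a weak equivalence.

In general, we show that $B^tA^{(j)}\cup G\to B^tA'^{(j)}$ is a weak equivalence for $j\ge k$. For $j=k$, both sides receive a weak equivalence from $B^tA^{(k-1)}\cup G_k\cup G$, by (4). For $j>k$, again by (4), the map is equivalent to the one obtained from the previous case by attaching the discs $G_j$ to both sides. Now take the union over $j$. ∎

### The comparison

**5.3 The singular construction.** Consider triples $(A,Y,h)$, with $A$ cellular and $h:B^tA\to Y$ a map in $\mathcal M$. A morphism of triples consists of a strict map sending generators to generators and a compatible map in $\mathcal M$. Fix a functorial fibrant replacement by trivial cofibrations.

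We define triples $(A^{[k]},Y^{[k]},h)$. To start, $A^{[-1]}=A$, and $Y^{[-1]}$ is the fibrant replacement of $Y$. At stage $k$, let $G$ be the set of pairs consisting of a $k$-frame of $A^{[k-1]}$ and a filler of it in $Y^{[k-1]}$. Add $G$ as a set of generators to obtain $A^{[k]}$. Let $Y^{[k]}$ be the fibrant replacement of the pushout of
$$Y^{[k-1]}\longleftarrow B^tA^{[k-1]}\cup G\longrightarrow B^tA^{[k]} .$$
By Lemma 5.2, the map $Y^{[k-1]}\to Y^{[k]}$ is a trivial cofibration.

Let $S=S(A,Y)$ be the union of the $A^{[k]}$, and let $Y^\infty$ be the fibrant replacement of the union of the $Y^{[k]}$. We have a map $h:B^tS\to Y^\infty$. Mark the cells of $S$ inverted by $h$; these include the thin cells.

Every $k$-frame of $S$ lies in $A^{[k-1]}$. Its spaces of fillers in $Y^{[k-1]}$ and in $Y^\infty$ are equivalent, so each component contains the disc of a generator. Hence $h$ restricts to a presentation. By Theorem 3.5, $S$ is a strict opetopic $(\infty,n)$-category.

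Finally, let $Y^\sharp$ be the pushout of $Y^\infty\leftarrow B^tS\to BS$. It is obtained by attaching copies of $\mathbb J^k$ to invertible cells, so $Y^\infty\to Y^\sharp$ is a weak equivalence. With Theorem 3.5, we get weak equivalences
$$Y\longrightarrow Y^\sharp\longleftarrow BS(A,Y).\tag{5}$$
All of this is functorial in the triple.

**5.4 Theorem.** *Let $\mathrm{Str}_n$ be the category of strict opetopic $(\infty,n)$-categories and strict functors. Realisation induces an equivalence of $\infty$-categories*
$$\mathrm{Str}_n[\text{equivalences}^{-1}]\ \simeq\ \mathrm{Cat}_n .$$

*Proof.* By Corollary 3.7, the functor $B:\mathrm{Str}_n\to\mathcal M$ preserves and reflects equivalences. By (5), the functor $S(\emptyset,-):\mathcal M\to\mathrm{Str}_n$ then preserves them, and $BS(\emptyset,-)$ is joined to the identity by natural weak equivalences. It remains to treat the other composite.

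For $X\in\mathrm{Str}_n$, define inductively a cellular object $QX$ and a strict map $q:QX\to X$. There is one generator for each pair consisting of a frame $\varphi$ of $QX$ and a cell of $X$ of frame $q\varphi$. With the induced marking, $q$ is a trivial fibration, so $QX\in\mathrm{Str}_n$ by Lemma 1.9. The triple $(QX,BX,B^tQX\to BX)$ is functorial in $X$. We obtain natural strict maps
$$X\longleftarrow QX\longrightarrow S(QX,BX)\longleftarrow S(\emptyset,BX).$$

The first is an equivalence. Let $h$, with values in $Y^\infty$, be the presentation for $S(QX,BX)$. Since $BX\to Y^\infty$ is a weak equivalence, $Z_0(X)\to Y^\infty$ is a presentation. Hence the restriction of $h$ to $QX$ is a presentation.

The restriction of $h$ to $S(\emptyset,BX)$ is also a presentation. Indeed, it is the presentation constructed in 5.3 followed by a map between two fibrant replacements of $BX$. So the last two maps preserve universal cells, and they are equivalences by Corollary 3.7. ∎

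An *$(n,n)$-category* is an $(\infty,n)$-category whose $n$-fold iterated hom-spaces are discrete. These are the weak $n$-categories of the Segal-type theories.

**5.5 Corollary.** *Strict opetopic $n$-categories and strict functors, localised at the equivalences, form the $\infty$-category of $(n,n)$-categories.*

*Proof.* Let $\mathcal T\subset\mathrm{Str}_n$ consist of the objects whose realisation is an $(n,n)$-category. The proof of Theorem 5.4 restricts to $\mathcal T$. Given a presentation for $X$, every $n$-fold hom-space of $Y$ is equivalent to some $Y_n(\varphi)$. So $X\in\mathcal T$ if and only if $Y_n$ is discrete. This holds for $n$-categories, as we saw in the proof of Theorem 4.3.

For $X\in\mathcal T$, define $\bar X$ as follows. Below dimension $n$ it agrees with $X$. We let $\bar X_n=Y_n$, and $\bar X_{k+1}=\int\bar X_k$ for $k\ge n$. By Lemma 3.4, the map $X_n\to\bar X_n$ is a surjective homomorphism, which identifies $x$ and $y$ exactly when there is a cell $x\to y$. Hence $\bar X$ has a strict composition, and there is a natural strict map $X\to\bar X$.

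For $k>n$, the space $Y_k(D,y)$ is contractible if $h(D)\simeq h(y)$, and is empty otherwise. By induction, $\bar X_k$ has the same values as $Y_k$ on corresponding frames. Also, equivalent $n$-cells are simultaneously universal, so the marking descends. Thus $X\to\bar X$ is a trivial fibration, and $\bar X$ is a strict opetopic $n$-category by Lemma 1.9. So the inclusion of the strict $n$-categories in $\mathcal T$ becomes an equivalence after localisation. ∎

## 6 Homotopy types

An *opetopic $\omega$-groupoid* is an opetopic $(\infty,0)$-category. A strict one is thus an opetopic set with strict composition in which, with all cells of positive dimension marked, the contexts $-\circ u$ are balanced. For a $0$-cell $x$, put $x_0=x$ and $x_{k+1}=\kappa_{x_k}$. These are its iterated identities.

**6.1 Corollary.** *Strict opetopic $\omega$-groupoids and strict functors, localised at the equivalences, form the $\infty$-category of spaces. For $k\ge1$, the group $\pi_k(BX,x)$ is the set of cells $x_{k-1}\to x_{k-1}$, taken modulo $(k+1)$-cells, under composition.*

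*Proof.* The first statement is Theorem 5.4 for $n=0$. For a presentation with values in $Y\simeq BX$, we have $Y_k(x_{k-1},x_{k-1})\simeq\Omega^k_xY$ by Proposition 2.4. Now apply Lemma 3.4 and 2.5. ∎

**6.2 Degenerate groupoids.** Let $Y$ be an $(m-1)$-connected space, with $m\ge1$. Run the construction of 5.3 from the empty object, but with only one generator in dimension $0$ and none in dimensions $1,\dots,m-1$. For $k<m$ each $k$-frame then contains exactly one cell, since $\int$ takes terminal algebras to terminal operads. The spaces of fillers in these dimensions are connected, so we still have a presentation.

Hence $Y$ is realised by a strict opetopic $\omega$-groupoid whose cells below dimension $m$ are precisely the opetopes.

**6.3 Example: the $2$-sphere.** Take $Y=S^2$ and $m=2$. The groupoid $X$ has one object and one arrow, which is the situation of Simpson's counterexample. Its $2$-cells form a planar operad $X_2$. The thin ones are operations $\mu_r\in X_2(r)$, for $r\geq0$, forming a copy of the associative operad. So $X_2$ is a multiplicative operad, a structure related to double loop spaces by McClure and Smith [19].

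Vertical composition makes $X_2(1)$ a monoid. Two cells $\alpha,\beta\in X_2(1)$ can also be placed side by side, giving $\mu_2\circ(\alpha,\beta)\in X_2(2)$, and interchange holds strictly. To return to $X_2(1)$ one must divide by $\mu_2$.

Suppose the equation
$$(\alpha*\beta)\circ\mu_2=\mu_2\circ(\alpha,\beta)$$
always had a unique solution. Then $*$ would satisfy interchange with $\circ$. Composing with $\mu_0$ would show that it is unital. The Eckmann–Hilton argument would then make $X_2(1)$ commutative.

But the context $-\circ\mu_2$ is only balanced, so the equation can be solved only up to a $3$-cell. The argument yields a $3$-cell between $\alpha\circ\beta$ and $\beta\circ\alpha$, and no law makes that cell an identity. By Corollary 6.1, $X$ retains all the homotopy groups of $S^2$.
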